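# The Brown–Peterson spectrum is an $\mathbb E_5$-algebra over $MU$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $BP$ is an $\mathbb E_5$-$MU$-algebra at every prime, improving the $\mathbb E_4$-ring structure of Basterra and Mandell. At $p=2$ this is the largest possible structure over $MU$. The construction lifts to Real homotopy theory. There it gives the $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R}$-algebra structure on $BP_{\mathbb R}\langle n\rangle$ predicted by Hahn and Wilson, and an $\mathbb E_{2+3\sigma}$-structure on $BP_{\mathbb R}$.

## 1. Introduction

The question of how commutative $BP$ can be goes back to May. The best previous bounds known to me are these.

* Basterra and Mandell [BM] proved that $BP$ is an $\mathbb E_4$-ring and an $\mathbb E_4$-retract of $MU_{(p)}$. In particular, it is an $\mathbb E_3$-$MU$-algebra.
* Lawson [L] for $p=2$, and Senger [S] for odd $p$, proved that $BP$ is not an $\mathbb E_{2(p^2+2)}$-ring and receives no $\mathbb E_{2p+3}$-map from $MU$.

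Lawson [L, §1.3] raised the problem of which $m$ allow an $\mathbb E_m$-$MU$-algebra structure on $BP$. Senger [S, §1.3] asked about the largest $\mathbb E_m$-ring structure. We raise both lower bounds at every prime, and we settle the first problem at $p=2$.

**Theorem A.** *For every prime $p$, the spectrum $BP$ admits an $\mathbb E_5$-$MU$-algebra structure extending its $\mathbb E_4$-ring structure. For $p=2$, it admits an $\mathbb E_m$-$MU$-algebra structure if and only if $m\le5$.*

The new content is existence. The matching upper bound is read off from a computation of Lawson.

Let $\sigma$ be the sign representation of $C_2$, and let $\rho=1+\sigma$. Hahn and Wilson constructed $\mathbb E_3$-$MU$-algebra forms of $BP\langle n\rangle$. They predicted an $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R}$-algebra structure on $BP_{\mathbb R}\langle n\rangle$, noting that its fixed points were not even known to be homotopy associative [HW, Remark 1.0.14].

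For general $n$, the best previous result is the $\mathbb E_\sigma$-structure of Quinn and Zhu [QZ3], which does not give a multiplication on fixed points. For $BP_{\mathbb R}$, an $\mathbb E_\rho$-structure was constructed in [QZ1], and the best previous result is $\mathbb E_{2\rho}=\mathbb E_{2+2\sigma}$; see [QZ2].

**Theorem B.** *Let $p=2$.*

1. *For every $n\ge0$ there are polynomial generators $\bar x_i\in\pi^{C_2}_{i\rho}MU_{\mathbb R(2)}$ such that*
$$BP_{\mathbb R}\langle n\rangle=MU_{\mathbb R(2)}/(\bar x_i: i\neq 2^j-1\text{ for }1\le j\le n)$$
*is an $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R}$-algebra. In particular, $BP_{\mathbb R}\langle n\rangle^{C_2}$ is an $\mathbb E_1$-ring.*
2. *$BP_{\mathbb R}$ is an $\mathbb E_{2+3\sigma}$-$MU_{\mathbb R}$-algebra.*

As in [HW], a choice of generators in (1) is unavoidable, by [St, Remark 6.5]. We do not determine the largest $\mathbb E_m$-ring structure on $BP$, or the largest structure over $MU$ at odd primes.

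### Method

The key idea of Quinn and Zhu [QZ1] is to treat a structured map as a cohomology class of a delooping, with coefficients in units. When the delooping is a Wilson space, such classes are unobstructed and lift to Real classes. This builds on Chadwick–Mandell [CM] and Hahn–Raksit–Wilson [HRW].

Quinn and Zhu use these classes as orientations. We use them as twists, and realize $BP$ as the Thom spectrum of a five-fold loop map
$$BW\longrightarrow BSL_1\big(MU_{(p)}\otimes\Sigma^\infty_+W'\big),$$
where $W$ and $W'$ are Wilson spaces. The space $W$ imposes too many relations, and $W'$ supplies extra generators to cancel them, as in an Eilenberg swindle. The heart of the proof is Proposition 5. It shows that the relations forced on us by the loop structure are always independent.

Quotients were realized as $\mathbb E_1$-Thom spectra over $SU$ in [BSS]. Cranford [C] realized $H\mathbb Z_{(p)}$ as an $\mathbb E_3$-Thom spectrum over $SU$.

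### Notation

Put $H=H\mathbb F_p$, $M=MU_{(p)}$, and $E[X]=E\otimes\Sigma^\infty_+X$. Write $M_*=\mathbb Z_{(p)}[x_1,x_2,\dots]$, where $|x_i|=2i$ and $x_{p^j-1}=v_j$ comes from $BP_*$.

Homology has $\mathbb F_p$ coefficients unless otherwise stated. For a connected infinite loop space $X$, let $Q_iX$ and $P_iX$ be the indecomposables and primitives of $H_*X$ **in degree $2i$**. We call $i$ the *weight*. These groups are zero if $i$ is not a positive integer.

## 2. Homological preliminaries

A connective $\mathbb E_\infty$-$H$-algebra $C$ with $\pi_0C=\mathbb F_p$ is canonically augmented. Put $\operatorname{Bar}C=H\otimes_CH$. Its homotopy is a Hopf algebra, naturally in $C$. There is a natural suspension
$$s:\pi_{>0}C\to\pi_{*+1}\operatorname{Bar}C,$$
which kills decomposables and takes primitive values. For $C=H[X]$ we have $\operatorname{Bar}C=H[BX]$, and $s$ is the homology suspension.

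Call a connected infinite loop space $X$ *polynomial* if $H_*X$ is a polynomial algebra of finite type on generators of even degree.

**Lemma 1.** *Let $X$ be polynomial.*

*(a) The map $s^2:Q_iX\to P_{i+1}B^2X$ is an isomorphism, and $H^*B^2X$ is a polynomial algebra on generators of even degree.*

*Suppose that $B^2X$ is also polynomial.*

*(b) There are exact sequences, natural for maps of Hopf algebras,*
$$0\to P_{d/p}B^2X\xrightarrow{\,(-)^p\,}P_dB^2X\to Q_dB^2X\to Q_{d/p}B^2X\to0.$$

*(c) If $x\in Q_iX$ is nonzero and $s^4x=0$, then $i+1=p(j+1)$ for some $j\ge1$, and $s^2x=(s^2x')^p$ for some $x'\in Q_jX$.*

*Proof.* (a) The bar spectral sequence for $H_*BX$ has an exterior $E^2$-term generated in filtration one, so it collapses. Thus $H_*BX$ is exterior on the suspensions of the generators of $H_*X$. At $p=2$ their squares vanish because they lie in filtration at most one, which is zero in positive even degrees.

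The cohomology bar spectral sequence for $B^2X$ then has a polynomial $E_2$-term, on classes of filtration one and even total degree dual to these exterior generators. It collapses too, which gives (a).

(b) A primitive in a connected commutative Hopf algebra over $\mathbb F_p$ is decomposable exactly when it is a $p$th power [MM, Proposition 4.21]. If the algebra is polynomial, Frobenius is injective on it and on its tensor square. The $p$th root of a primitive is therefore unique and primitive. This gives exactness at the first two terms. Applying the same argument to $H^*B^2X$ and dualizing gives exactness at the other two.

(c) By (a) for $B^2X$, the primitive $s^2x$ is decomposable. Now apply (b), and then (a) for $X$. ∎

The space $BU$ is polynomial, and $B^2BU\simeq BSU$ as infinite loop spaces. The covering map $\beta:BSU\to BU$ is an infinite loop map, and Whitney sum gives an equivalence of spaces $BSU\times\mathbb{CP}^\infty\to BU$. Hence $H_*BSU$ is a Hopf subalgebra of $H_*BU$. By Borel's structure theorem it is polynomial. Its Poincaré series shows that it has one generator in each weight $d\ge2$.

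The next even delooping, $B^4BU=B^2BSU$, is not polynomial. The following substitute is enough for us.

**Lemma 2.** *Suppose that $d$ is not a power of $p$, and let $a\in Q_dBSU$. If $(s^2a)^p=0$ in $H_*B^2BSU$, then $a=0$.*

*Proof.* The quotient of $H_*BU$ by the ideal generated by $\widetilde H_*BSU$ is the divided power algebra $H_*\mathbb{CP}^\infty$. So there is an exact sequence
$$Q_dBSU\xrightarrow{\beta_*}Q_dBU\to Q_d\mathbb{CP}^\infty\to0.$$
The last group vanishes and the first two are one-dimensional. Hence $\beta_*$ is an isomorphism.

The map $B^2\beta$ sends $(s^2a)^p$ to $(s^2\beta_*a)^p$ in the domain $H_*B^2BU$. Thus $s^2\beta_*a=0$, and Lemma 1(a) gives $a=0$. ∎

By a *Wilson space* we mean $\Omega^\infty A$, where
$$A=\bigoplus_\alpha\Sigma^{2n_\alpha}MU,\qquad n_\alpha\ge1,$$
and each value of $n_\alpha$ occurs finitely often. Wilson proved that the integral homology of $\Omega^\infty\Sigma^{2n}MU$, for $n\geq 1$, is a polynomial algebra of finite type on even generators [W, Corollary 3.4]. The same therefore holds for every Wilson space. If $W$ is a Wilson space, so is $B^2W$.

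## 3. Construction of the twist

We treat two cases together.

* **Case I:** $k=3$ and $S=\{i\ge1: i+1\text{ is not a power of }p\}$.
* **Case II:** $k=2$ and $S=\{i\ge1: i\ne p^j-1\text{ for }1\le j\le n\}$, for a fixed $n\ge0$.

The set $S$ indexes the generators to be killed. In both cases,
$$j\in S\ \Longrightarrow\ p(j+1)-1\in S.\tag{1}$$

Choose Wilson spaces $W=\Omega^\infty A$ and $W'=\Omega^\infty A'$ such that
$$\dim Q_iW-\dim Q_iW'=\begin{cases}1&i\in S,\\0&i\notin S.\end{cases}\tag{2}$$
This is possible by induction on $i$. Adding a summand $\Sigma^{2i}MU$ to $A$ or $A'$ raises the corresponding dimension by one in weight $i$ and changes nothing in lower weights.

Put $R=M[W']$, an $\mathbb E_\infty$-$M$-algebra. The Atiyah–Hirzebruch spectral sequences collapse, so $\pi_*R$ and $M_*W$ are polynomial over $M_*$ on even generators in reduced homology.

Let $Q_iR$ be the degree $2i$ part of $J/(J^2+pJ)$, where $J=\pi_{>0}R$. Use the same notation for $M$ and $M[W]$. Splitting off reduced homology gives
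$$Q_iR=Q_iM\oplus Q_iW',\qquad Q_i(M[W])=Q_iM\oplus Q_iW,\qquad Q_iM=\mathbb F_p\{x_i\}.$$

Let $SL_1R$ be the identity component of $GL_1R$, and consider a map of pointed spaces
$$f:B^{2k}W\longrightarrow B^{2k}SL_1R.$$
The map $\Omega^{2k}f$ induces an $\mathbb E_{2k}$-$M$-algebra map $\varphi_f:M[W]\to R$. On indecomposables this gives
$$q(f)=(q^0,q^1):Q_iW\longrightarrow Q_iM\oplus Q_iW'.$$

Put $\bar q=(q^0,q^1)$ if $i\in S$, and $\bar q=q^1$ if $i\notin S$. By (2), the source and target of $\bar q$ have the same dimension. Call $f$ **good in weight $i$** if $\bar q$ is an isomorphism in that weight. Our aim is to find an $f$ that is good in every weight.

Define
$$K_i=\ker\big(s^{2k}:Q_iW\to H_{2i+2k}B^{2k}W\big).$$
We first show that $q(f)$ can be changed freely away from $K_i$. We then show that no change is needed on $K_i$.

### 3.1. Changing the map

**Lemma 3.**

*(a) For the group structure on $[B^{2k}W,B^{2k}SL_1R]$, we have $q(f+g)=q(f)+q(g)$.*

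*(b) If $g$ lifts to $B^{2k}\tau_{\ge2i}SL_1R$, then $q(g)=0$ in weights below $i$.*

*(c) Every linear map $\delta:Q_iW\to Q_iR$ that vanishes on $K_i$ equals $q(g)$ in weight $i$ for some $g$ as in (b).*

*Proof.* (a) The map $\Omega^{2k}(f+g)$ is a pointwise product, so $\varphi_{f+g}$ is the convolution of $\varphi_f$ and $\varphi_g$. For $w\in\widetilde M_*W$, the coproduct is $w\otimes1+1\otimes w+\sum w'\otimes w''$, with $w'$ and $w''$ of positive degree. The last sum contributes only decomposables.

(b) Put $F=\tau_{\ge2i}SL_1R$. On reduced homology, $\varphi_g$ factors through $\widetilde M_*F$, which vanishes below degree $2i$. We also record that
$$\widetilde M_{2i}F=H_{2i}(F;\mathbb Z_{(p)})=\pi_{2i}F=\pi_{2i}R,$$
and that the map $\widetilde M_{2i}F\to\pi_{2i}R$ is the identity under this identification.

(c) Since $\delta$ kills $K_i$, it factors through $s^{2k}$. The integral homology of $B^{2k}W$ is free, so we can choose a homomorphism
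$$\kappa:H_{2i+2k}(B^{2k}W;\mathbb Z)\to\pi_{2i}R$$
such that $\kappa s^{2k}$ reduces to $\delta$.

Regard $\kappa$ as a map from $B^{2k}W$ to the bottom Postnikov stage of $B^{2k}F$. The homotopy groups of $B^{2k}F$ are in even degrees. The obstructions to lifting $\kappa$ therefore lie in odd-degree cohomology of $B^{2k}W$, which vanishes. Let $g$ be a lift. Then $\Omega^{2k}g:W\to F$ induces $\kappa s^{2k}$ on integral homology in degree $2i$. By the observation in (b), $q(g)=\delta$ in weight $i$. ∎

### 3.2. The part of the map that cannot be changed

Put $T=BU\times W'$. The multiplicative Thom isomorphism [AB] gives $H\otimes R\simeq H[T]$ as $\mathbb E_\infty$-$H$-algebras. Apply $\operatorname{Bar}^m$ to the $\mathbb E_\infty$-map
$$H[SL_1R]\to H\otimes R\simeq H[T],$$
and precompose with the map induced by the loop map $\Omega^{2k-m}f$. This gives ring homomorphisms
$$h_m:H_*B^mW\longrightarrow H_*B^mT=H_*B^mBU\otimes H_*B^mW',\qquad 0\le m<2k.$$
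They commute with $s$, and they are Hopf algebra maps for $m\ge1$. On indecomposables,
$$h_0=(\eta q^0,\ q^1),\tag{3}$$
where $\eta:Q_iM\to Q_iBU$ is the Hurewicz map. By the theorem of Milnor and Novikov, $\eta$ is an isomorphism when $i+1$ is not a power of $p$.

**Lemma 4.** *Suppose that $x\in Q_iW$ and $x'\in Q_jW$ satisfy $s^2x=(s^2x')^p$, where $i+1=p(j+1)$. For each $\epsilon\in\{0,1\}$, if $q^\epsilon x=0$, then $q^\epsilon x'=0$.*

*Proof.* Apply $h_2$ and project to the two factors. By (3),
$$s^2q^1x=(s^2q^1x')^p\ \text{ in }H_*B^2W',\qquad s^2\eta q^0x=(s^2\eta q^0x')^p\ \text{ in }H_*BSU.$$
Both rings are domains, and $s^2$ is injective on the indecomposables of $W'$ and $BU$. This proves the lemma unless $\epsilon=0$ and $j+1$ is a power of $p$.

That remaining case is used only in Case II. Put $C=H\otimes_MH\mathbb Z_{(p)}$. As in Lemma 1(a), the Künneth spectral sequence shows that $\pi_*C$ is exterior on
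$$\operatorname{Tor}_1^{M_*}(\mathbb F_p,\mathbb Z_{(p)})=Q_*M,$$
shifted up one degree. The bar spectral sequence of $C$ is concentrated in even degrees, so we obtain an injection $s^2:Q_*M\to\pi_*\operatorname{Bar}C$. Moreover,
$$\operatorname{Bar}C\simeq H\otimes_{H\mathbb Z_{(p)}}\mathrm{THH}(\mathbb Z_{(p)}/MU).$$
The ring $\pi_*\mathrm{THH}(\mathbb Z_{(p)}/MU)$ is polynomial over $\mathbb Z_{(p)}$, by the case $n=0$ of the Polynomial THH Theorem of [HW]. So $\pi_*\operatorname{Bar}C$ is a domain.

The $\mathbb E_\infty$-maps $M[SL_1R]\to R\to M$ and $M\to H\mathbb Z_{(p)}$ induce an $\mathbb E_\infty$-map
$$H[BSL_1R]=H\otimes_{M[SL_1R]}M\longrightarrow C.$$
Its composite with $H[BW]=H\otimes_{M[W]}M\to H[BSL_1R]$ induces $q^0$ on $\operatorname{Tor}_1$. Apply $\operatorname{Bar}$ to the displayed map and precompose with $\Omega^{2k-2}f$. This gives a ring map $H_*B^2W\to\pi_*\operatorname{Bar}C$ that sends $s^2z$ to $s^2q^0z$ for every $z\in Q_*W$. Hence $s^2q^0x=(s^2q^0x')^p$ in a domain, and the claim follows. ∎

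**Proposition 5.** *If $f$ is good in all weights below $i$, then $\bar q$ is injective on $K_i$.*

*Proof.* Let $x\in K_i$ satisfy $\bar qx=0$.

**Step 1: it suffices to prove $s^4x=0$.** Suppose that $s^4x=0$ and $x\ne0$. By Lemma 1(c), we have $s^2x=(s^2x')^p$ with $x'\in Q_jW$ and $i+1=p(j+1)$.

Lemma 4 gives $q^1x'=0$. If $j\in S$, then $i\in S$ by (1), so $q^0x=0$, and Lemma 4 also gives $q^0x'=0$. In either case $\bar qx'=0$. Since $j<i$, goodness gives $x'=0$. Then $s^2x=0$, so $x=0$ by Lemma 1(a). This is a contradiction.

In Case II, $s^4x=0$ by the definition of $K_i$, so we are done. From now on assume Case I.

**Step 2: for $d\le i$, the map $h_2$ induces isomorphisms**
$$\begin{aligned}Q_dB^2W&\xrightarrow{\ \cong\ }Q_dBSU\oplus Q_dB^2W'&&\text{if }d\notin\{1,p,p^2,\dots\},\\ Q_dB^2W&\xrightarrow{\ \cong\ }Q_dB^2W'&&\text{if }d\in\{1,p,p^2,\dots\}.\end{aligned}\tag{4}$$

The same statements hold with $P_d$ in place of $Q_d$. For $d\geq2$ this follows from Lemma 1(a), formula (3), and goodness in weight $d-1$. For $d=1$ both sides vanish.

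If $p$ divides $d$, then $d$ and $d/p$ belong to the same line of (4). So (4) follows by induction on $d$ from Lemma 1(b) and the five lemma. For the first line, use the Hopf algebra map $h_2$. For the second, use its composite with the projection to $H_*B^2W'$.

**Step 3: $s^4x=0$.** Suppose not. We know that $s^6x=0$. Apply Lemma 1(c) to $B^2W$ and the class of $s^2x$ in $Q_{i+1}B^2W$. This gives
$$i+2=p(d+1),\qquad s^4x=(s^2y)^p\quad\text{for some }y\in Q_dB^2W.$$
In particular $d\le i$.

Since $p$ divides $i+2$ and $i\geq1$, the number $i+1$ is not a power of $p$. Thus $i\in S$, so $q^0x=q^1x=0$. By (3), $h_0x$ is decomposable. Therefore
$$(s^2h_2y)^p=h_4(s^4x)=s^4h_0x=0.$$

Write the class of $h_2y$ as $(a,b)\in Q_dBSU\oplus Q_dB^2W'$. Projecting to the two factors of $B^4T$ gives $(s^2a)^p=0$ and $(s^2b)^p=0$.

The ring $H_*B^4W'$ is a domain, so $b=0$ by Lemma 1(a). If $d$ is a power of $p$, the second line of (4) now gives $y=0$. Otherwise Lemma 2 gives $a=0$, and the first line of (4) gives $y=0$. Hence $s^4x=0$, a contradiction. ∎

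**Proposition 6.** *There is a map $f$ that is good in every weight.*

*Proof.* Start with $f_1=0$. Suppose that $f_i$ is good in weights below $i$.

By Proposition 5 and (2), the restriction of $\bar q$ to $K_i$ extends to an isomorphism $t$ from $Q_iW$ to the target of $\bar q$. That target is a summand of $Q_iR$. So we may regard $t-\bar q$ as a map $\delta:Q_iW\to Q_iR$ that vanishes on $K_i$. Choose $g_i$ for this $\delta$ by Lemma 3(c). Then $f_{i+1}=f_i+g_i$ is good in all weights up to $i$.

The images of the $f_i$ in $[B^{2k}W,B^{2k}\tau_{<2i}SL_1R]$ are compatible. By the Milnor sequence they come from a single map $f$. Each difference $f-f_i$ lifts to $B^{2k}\tau_{\ge2i}SL_1R$. By Lemma 3(a) and (b), $q(f)=q(f_i)$ in weights below $i$. ∎

## 4. Proof of Theorem A

Fix $f$ as in Proposition 6, in either case. Let $E$ be the $R$-module Thom spectrum of
$$\Omega^{2k-1}f:BW\longrightarrow BSL_1R.$$
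The Thom spectrum of an $m$-fold loop map to $BGL_1R$ is an $\mathbb E_m$-$R$-algebra [AB, Corollary 3.2]. So $E$ is an $\mathbb E_{2k-1}$-$R$-algebra, and hence an $\mathbb E_{2k-1}$-$MU$-algebra.

By the description of Thom spectra as homotopy orbits [ABGHR],
$$E\simeq R\otimes_{M[W]}M,$$
where $M[W]$ acts on $R$ through $\varphi_f$ and on $M$ through the augmentation.

Write $M_*W=M_*[w_1,w_2,\dots]$, with the $w_t$ in reduced homology. Goodness says that the classes $\varphi_f(w_t)$, together with the $x_i$ for $i\notin S$, form a basis of $Q_*R$. By Nakayama's lemma they generate $\pi_*R$. By counting ranks they are polynomial generators:
$$\pi_*R=\mathbb Z_{(p)}[x_i:i\notin S][\varphi_f(w_1),\varphi_f(w_2),\dots].\tag{5}$$

In particular, the $\varphi_f(w_t)$ form a regular sequence. The $E^2$-term of the Künneth spectral sequence for $E$ is their Koszul homology, so it is concentrated in homological degree zero. Thus the unit $M\to E$ induces an isomorphism
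$$\mathbb Z_{(p)}[x_i:i\notin S]\xrightarrow{\ \cong\ }\pi_*E.\tag{6}$$

**Existence.** In Case I, (6) says that $BP\to M\to E$ is an equivalence. Since $2k-1=5$, this makes $BP$ an $\mathbb E_5$-$MU$-algebra.

A self-map of $BP$ that is an isomorphism on $\pi_0$ is an equivalence, because $H^*BP$ is of finite type and cyclic over the Steenrod algebra. We may therefore take $BP\to M$ to be the $\mathbb E_4$-map of [BM]. This shows that our structure extends theirs.

**Sharpness at $p=2$.** Write $\pi_*(H\otimes_MH)=\Lambda(sx_0,sx_1,\dots)$, where $x_0=2$ and $|sx_i|=2i+1$. Lawson [L, §4.4] computed the Dyer–Lashof operation
$$Q^{10}(sx_2)\equiv sx_7\quad\text{modulo decomposables}.$$
He used this to exclude an $\mathbb E_7$-map $MU\to BP$ [L, Remark 4.4.7]. His argument also applies to $\mathbb E_6$-$MU$-algebras, as follows.

Suppose that $E'$ is an $\mathbb E_6$-$MU$-algebra with underlying spectrum $BP$. The composite $BP\to M\to E'$ is an isomorphism on $\pi_0$, hence an equivalence. After changing generators by decomposables, we have
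$$\pi_*E'=M_*/(x_i:i\ne2^j-1).$$
By the Künneth spectral sequence, the ring $\pi_*(H\otimes_ME')$ is generated by the classes $sx_i$ with $i\ne2^j-1$. It contains $sx_2$, and all its elements of degree $15$ are decomposable.

Truncation gives a map $H\otimes_ME'\to H\otimes_MH$ of $\mathbb E_6$-$H$-algebras. On a class of degree $5$, the operation $Q^{10}$ is the top operation of an $\mathbb E_6$-algebra. It is therefore defined on $sx_2$ and preserved by this map [BMMS, III.3]. So $sx_7$ is decomposable, which is false. This proves Theorem A. ∎

## 5. Proof of Theorem B

Let $p=2$ and $M_{\mathbb R}=MU_{\mathbb R(2)}$. A genuine $C_2$-spectrum $X$ is *strongly even* [HM] if its underlying spectrum is even, $\pi^{C_2}_{*\rho-1}X=0$, and restriction $\pi^{C_2}_{*\rho}X\to\pi^e_{2*}X$ is an isomorphism. We use four known results.

**(R1)** A $C_2$-spectrum with even underlying spectrum is strongly even if and only if $\pi^{C_2}_{*\rho-i}=0$ for $i=1,2,3$ (Greenlees; see [QZ1, §5.1]). An underlying equivalence between strongly even spectra is an equivalence [HM, Lemma 3.4]. Both $M_{\mathbb R}$ and $BP_{\mathbb R}$ are strongly even, and their slices are sums of spectra $\Sigma^{j\rho}H\underline{\mathbb Z}_{(2)}$ [HK, HM].

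In the first statement, the condition for $i=2$ implies the other two [QZ1, §5.1]. It follows that strongly even spectra are closed under extensions, filtered colimits, $\rho$-suspensions, and cofibers of maps that are injective on underlying homotopy.

**(R2)** The spectrum $H\underline{\mathbb Z}\otimes\Omega^\infty\Sigma^{m\rho}MU_{\mathbb R}$ is a sum of spectra $\Sigma^{j\rho}H\underline{\mathbb Z}$ [HH, Theorem 2]. We say that this space has *$\rho$-free homology*.

**(R3)** If a pointed $C_2$-space $Y$ has $\rho$-free homology of finite type and $F$ is strongly even, then the mapping $C_2$-spectrum $\operatorname{map}(\Sigma^\infty Y,F)$ is strongly even [QZ1, §5.3]. The unit spectrum $gl_1$ of a strongly even $C_2$-$\mathbb E_\infty$-ring is strongly even [QZ1, §5.1].

**(R4)** For a $C_2$-$\mathbb E_\infty$-ring $L$, the Thom spectrum functor from $C_2$-spaces over $\operatorname{Pic}(L)$ to $L$-modules preserves colimits, is symmetric monoidal, and commutes with passage to underlying objects. It takes $\mathbb E_V$-maps to $\mathbb E_V$-$L$-algebras [QZ1, §4.1].

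### Lifting the twist

Replace each summand $\Sigma^{2m}MU$ of $A$ and $A'$ by $\Sigma^{m\rho}MU_{\mathbb R}$. This gives $C_2$-spectra $A_{\mathbb R}$ and $A'_{\mathbb R}$, with infinite loop spaces $W_{\mathbb R}$ and $W'_{\mathbb R}$. Put $Y=\Omega^\infty\Sigma^{k\rho}A_{\mathbb R}$. By (R2) and the stable splitting of products, these three spaces have $\rho$-free homology of finite type.

Consider the $C_2$-$\mathbb E_\infty$-rings
$$L=M_{\mathbb R}[W'_{\mathbb R}],\qquad \Gamma=L[W_{\mathbb R}].$$
Their underlying rings are $R$ and $R[W]$. Both are strongly even. Indeed, tensor the slice tower of $M_{\mathbb R}$ with the relevant space. Every finite stage is strongly even by (R1) and (R2), and the connectivity of the remainder tends to infinity.

By (R3), the map $f$ of Proposition 6 lifts to an equivariant pointed map
$$f_{\mathbb R}:Y\longrightarrow\Omega^\infty\Sigma^{k\rho}gl_1L.$$
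Put $V=k\rho-1=(k-1)+k\sigma$. Taking $V$-fold loops gives an $\mathbb E_V$-map
$$\Omega^Vf_{\mathbb R}:BW_{\mathbb R}\longrightarrow BGL_1L\subset\operatorname{Pic}(L).$$
By (R4), its Thom spectrum $E_{\mathbb R}$ is an $\mathbb E_V$-$L$-algebra, and hence an $\mathbb E_V$-$MU_{\mathbb R}$-algebra. Its underlying spectrum is the spectrum $E$ of Section 4.

**Lemma 7.** *$E_{\mathbb R}$ is strongly even.*

*Proof.* Since $V$ has a trivial summand, $\Omega^Vf_{\mathbb R}$ is in particular an $\mathbb E_1$-map. Write $BW_{\mathbb R}$ as the two-sided bar construction $B(*,W_{\mathbb R},*)$ in $C_2$-spaces over $\operatorname{Pic}(L)$. By (R4),
$$E_{\mathbb R}\simeq L\otimes_\Gamma L.$$
The right-hand module is defined by the augmentation. The left-hand module is defined by an algebra map whose underlying map is the $R$-linear extension of $\varphi_f$.

Lift the generators $w_t$ to classes $\bar w_t\in\pi^{C_2}_{*\rho}\Gamma$. The augmentation kills them, because restriction is injective on $\pi^{C_2}_{*\rho}L$. Put
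$$\Gamma_t=(\Gamma/\bar w_1)\otimes_\Gamma\cdots\otimes_\Gamma(\Gamma/\bar w_t).$$
The $w_t$ form a regular sequence, so each $\Gamma_t$ is strongly even by (R1).

Extend the augmentation over each $\Gamma/\bar w_t$ and multiply these extensions in $L$. This gives a $\Gamma$-module map $\operatorname{colim}_t\Gamma_t\to L$. It is an underlying equivalence, hence an equivalence. Therefore
$$E_{\mathbb R}\simeq\operatorname{colim}_t\,L\otimes_\Gamma\Gamma_t.$$

Each term is the cofiber of a map from a $\rho$-multiple suspension of the previous term to that term. Inductively, on underlying homotopy this map is multiplication by $\varphi_f(w_t)$ on
$$\pi_*R/(\varphi_f(w_1),\dots,\varphi_f(w_{t-1})).$$
It is injective by (5). So every term is strongly even by (R1), and so is the colimit. ∎

### Identifying the Thom spectrum

In Case I we have $V=2+3\sigma$. The composite $BP_{\mathbb R}\to M_{\mathbb R}\to E_{\mathbb R}$, whose first map is the Real Quillen splitting [HK], is an underlying equivalence by (6). It is an equivalence by Lemma 7 and (R1). This proves part (2).

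In Case II we have $V=1+2\sigma$. By (6), we can subtract a polynomial in $v_1,\dots,v_n$ from each $x_i$ with $i\in S$ so that it maps to zero in $\pi_*E$. The resulting $x_i$ are still polynomial generators of $M_*$.

Let $\bar x_i\in\pi^{C_2}_{i\rho}M_{\mathbb R}$ be their unique lifts. For $i\in S$, these map to zero in $E_{\mathbb R}$ by Lemma 7. Extend the unit over each $M_{\mathbb R}/\bar x_i$ and multiply in the $\mathbb E_1$-$M_{\mathbb R}$-algebra $E_{\mathbb R}$. This gives a module map
$$M_{\mathbb R}/(\bar x_i:i\in S)\longrightarrow E_{\mathbb R}.$$
It is an underlying equivalence between strongly even spectra, hence an equivalence.

Finally, the fixed point functor is lax symmetric monoidal, so $E_{\mathbb R}^{C_2}$ is an $\mathbb E_1$-ring. This proves part (1). ∎
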